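\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsfonts}

\newcommand{\Zdb}{\mathbb{Z}}
\newcommand{\Pdb}{\mathbb{P}}
\newcommand{\Edb}{\mathbb{E}}
\newcommand{\norm}[1]{\Vert#1\Vert}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{\bf Remark}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title[Random ergodic averages at the endpoint]{Pointwise Convergence for Random Ergodic Averages at the Endpoint of the Non-commutative $L^p$-scale}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $T$ be a positive Dunford--Schwartz operator on a semifinite von Neumann algebra $M$, and select each integer $n\geq1$ independently with probability $n^{-\alpha}$, where $0<\alpha<1$. Le Merdy and Zadeh showed that, almost surely, the ergodic averages of $T$ along the selected integers converge bilaterally almost uniformly on $L^p(M)$ for $1<p<\infty$. We prove that they converge on $L^1(M)$ for all $\alpha\leq\frac12$, and for all $\alpha<\frac23$ if $M$ is commutative. For arbitrary $\alpha$ and $M$, they converge on $L\log\log L$. In each case we obtain the corresponding weak type maximal inequality.
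\end{abstract}

\maketitle

\section{Introduction}\label{1}

Birkhoff's ergodic theorem holds for every integrable function, but its analogues along sparse sets of times need not. The averages along the squares converge almost everywhere on $L^p$ for $p>1$, by a theorem of Bourgain, and yet Buczolich and Mauldin \cite{BM} showed that they may diverge on $L^1$.
\smallskip

Random sets of times behave better. Let $(X_n)_{n\geq1}$ be independent Bernoulli variables with $\Pdb(X_n=1)=n^{-\alpha}$, and let $n_1<n_2<\cdots$ be the integers $n$ for which $X_n=1$. Then $n_k$ has order $k^{1/(1-\alpha)}$. Bourgain \cite{B} proved that, almost surely, the averages
\begin{equation}\label{RA}
\frac1k\sum_{i=1}^kT^{n_i}(x)
\end{equation}
associated with any measure-preserving transformation converge almost everywhere for $x\in L^p$, $p>1$. LaVictoire \cite{LaV} reached $p=1$ for $\alpha<\frac12$. The case $\alpha\geq\frac12$ is recorded as an open question by Christ \cite{Ch}. Burstein, Catani and Krause \cite{BCK} recently settled $\alpha=\frac12$. They suggest, without proof, that their approach may extend to $\alpha<\frac23$.
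\smallskip

On a semifinite von Neumann algebra $M$, almost everywhere convergence is replaced by bilateral almost uniform (b.a.u.) convergence. The natural operators are the positive Dunford--Schwartz operators, for which the individual ergodic theorem is due to Yeadon \cite{Y} on $L^1(M)$ and to Junge and Xu \cite{JX} on $L^p(M)$. Le Merdy and Zadeh \cite{LZ} proved that for these operators the averages \eqref{RA} converge b.a.u.\ on $L^p(M)$, for all $1<p<\infty$ and all $\alpha\in(0,1)$. With Cadilhac \cite{CLZ}, they obtained the case $p=1$ under two restrictions: $\alpha<\frac12$, and $T$ is a trace-preserving Jordan isomorphism. For primes and polynomial times, with $p>1$, see \cite{HW,HLRW}.
\smallskip

Our main result is Theorem \ref{5Main}. It asserts that almost surely, for every $M$ and every positive Dunford--Schwartz operator $T$ on $M$, the averages \eqref{RA} converge b.a.u.\ to the ergodic projection of $x$ in each of the following cases:
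\begin{itemize}
\item[(a)] $\alpha\leq\frac12$ and $x\in L^1(M)$;
\item[(b)] $\alpha<\frac23$, $M$ is commutative and $x\in L^1(M)$;
\item[(c)] $\alpha<1$ and $\tau\bigl(|x|\log\log(e^e+|x|)\bigr)<\infty$.
\end{itemize}
Case (a) extends the theorem of \cite{LZ} to $p=1$ with no further assumption on $T$, and contains the convergence theorems of \cite{LaV}, \cite{BCK} and \cite{CLZ}. Case (b) goes beyond the known range even for measure-preserving transformations. It covers every growth exponent less than $3$ and establishes the range suggested in \cite{BCK}. Case (c) weakens the integrability assumption of \cite{LZ} for every $\alpha$. For measure-preserving transformations, (c) is the bound one expects from Fourier decay (compare \cite{STW}); what is new there is the class of operators. We neither prove nor disprove convergence on $L^1(M)$ for all $\alpha<1$; see Remark \ref{5Open}.
\smallskip

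Two difficulties have to be overcome. First, a Dunford--Schwartz operator does not preserve projections, so a weak type inequality cannot be transferred from the shift in the usual way. We transfer instead an order inequality at a single scale, and add up the scales by using the monotonicity of $\tau((T^n(x)-t)_+)$ in $n$ and $t$. No Calder\'on--Zygmund decomposition is needed.

Second, the supremum of a random trigonometric polynomial exceeds its $L^2$-norm by a logarithmic factor. This factor accounts for the $\log\log$ in (c), and it must be removed in (a) and (b). In (b), we pass to a random sample of a level set, which is the idea of \cite{BCK}, and then count disjoint pairs of selected integers. Non-commuting projections have no joint level sets to sample. In (a), we use only that their correlations form a non-negative function with non-negative Fourier transform, and we apply Jensen's inequality alternately on the two sides of the Fourier transform.
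\smallskip

Section \ref{2} contains the operator-theoretic background. Section \ref{3} introduces the random model and the single-scale estimate. In Section \ref{4}, we remove the logarithm from that estimate in cases (a) and (b). The maximal inequalities and the convergence theorem are proved in Section \ref{5}.

\section{Preliminaries on tracial non-commutative $L^p$-spaces}\label{2}

Let $M$ be a von Neumann algebra with a normal semifinite faithful trace $\tau$. We refer to \cite{PX} for the spaces $L^p(M)$. For a self-adjoint $y$, we write $y_+$ for its positive part and $\chi_J(y)$ for its spectral projections. A sequence $(u_n)$ converges b.a.u.\ to $u$ if for each $\varepsilon>0$ there is a projection $e\in M$ with $\tau(1-e)<\varepsilon$ and $\norm{e(u_n-u)e}_\infty\to0$. We often use the inequality $\tau(1-\bigwedge_ie_i)\leq\sum_i\tau(1-e_i)$.

If $\Phi(t)=t$ or $\Phi(t)=t\log\log(e^e+t)$, we let $L^\Phi(M)$ be the Orlicz space of all $\tau$-measurable $x$ with $\tau(\Phi(|x|))<\infty$. In both cases $\Phi$ is convex, $\Phi(t)\geq t$, and $\Phi(2t)/\Phi(t)$ is bounded. Thus $L^\Phi(M)$ is a subspace of $L^1(M)$ spanned by its positive elements.

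\begin{lemma}\label{2Excess}
Let $y\in L^1(M)$ be self-adjoint.
\begin{itemize}
\item[(i)] If $t>0$, $b\in L^1(M)_+$ and $y\leq t+b$, then $\tau((y-t)_+)\leq\tau(b)$.
\item[(ii)] If $y\in M$, and if $D\in M$ satisfies $D\geq1$, then
$$
\tau\bigl((y-D)_+\bigr)\leq\tfrac14\norm{D^{-1/4}yD^{-1/4}}_2^2.
$$
\end{itemize}
\end{lemma}

\begin{proof}
(i) With $r=\chi_{(t,\infty)}(y)$, we have $\tau((y-t)_+)=\tau(r(y-t)r)\leq\tau(rbr)\leq\tau(b)$.

(ii) Let $r=\chi_{(0,\infty)}(y-D)$. Then $r\leq rDr\leq ryr$, so $\tau(r)<\infty$. Moreover
$$
\norm{D^{1/4}rD^{1/4}}_2^2=\tau(rD^{1/2}rD^{1/2}r)\leq\tau(rD).
$$
Put $c=\norm{D^{-1/4}yD^{-1/4}}_2$. The Cauchy--Schwarz inequality gives
$$
\tau\bigl((y-D)_+\bigr)=\tau(ry)-\tau(rD)\leq c\,\tau(rD)^{1/2}-\tau(rD)\leq c^2/4.\qedhere
$$
\end{proof}

The weight $D^{-1/4}(\cdot)D^{-1/4}$ is borrowed from Renner's proof of the quantum leftover hash lemma \cite{Re}.

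\section{Random ergodic averages}\label{3}

Fix $\alpha\in(0,1)$ and independent Bernoulli variables $(X_n)_{n\geq1}$ on $(\Omega,\Pdb)$, with means $\mu_n=n^{-\alpha}$. Set $Y_n=X_n-\mu_n$ and $W_L=\sum_{n\leq L}\mu_n$. By the strong law of large numbers, $\sum_{n\leq L}X_n\sim W_L$ almost surely. Unless stated otherwise, the constants $C$, and those implicit in $\lesssim$, depend only on $\alpha$.

We work on one dyadic block at a time. For $j\geq1$, put
$$
N=2^j,\qquad I=(N,2N]\cap\Zdb,\qquad A=\{a\in I:X_a=1\},
$$
$$
\delta=N^{-\alpha},\qquad m=\delta N,\qquad\Lambda=\log N.
$$
We add a subscript $j$ when several blocks are involved. Note that $\delta/2\leq\mu_a\leq\delta$ on $I$. For a sequence $c$, write $\widehat c(t)=\sum_{a\in I}c_ae^{2\pi iat}$. Abel summation gives
\begin{equation}\label{3Mu}
|\widehat\mu(t)|\lesssim\delta\min\bigl\{N,{\rm dist}(t,\Zdb)^{-1}\bigr\}.
\end{equation}

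\begin{lemma}\label{3Fourier}
For $N$ large, with probability at least $1-N^{-10}$,
\begin{equation}\label{3Good}
\norm{\widehat Y}_\infty\leq C\sqrt{m\Lambda}\qquad\hbox{and}\qquad m/4\leq|A|\leq2m.
\end{equation}
In particular, \eqref{3Good} holds almost surely for all large $j$.
\end{lemma}

\begin{proof}
For fixed $t$, Bernstein's concentration inequality gives $|\widehat Y(t)|\leq C\sqrt{m\Lambda}$ outside an event of probability $N^{-12}$, if $C$ is large enough. Since $\widehat Y$ has degree at most $2N$, its supremum is at most twice its maximum over a suitable set of $O(N)$ points. This proves the first estimate. The second is its value at $t=0$.
\end{proof}

The next property says that a sum over $A$ is dominated by a multiple of the full sum, up to a constant and an error of small trace.

\begin{definition}\label{3Def}
Let $\theta\colon[1,\infty)\to[0,\infty)$. We say that $A$ has property $(E_\theta)$ in $M$ if the following holds. Let $K\geq1$, and let $f_1,\ldots,f_{2N}\in M\cap L^1(M)$ satisfy $0\leq f_k\leq1$. Put $f_k=0$ for all other $k\in\Zdb$, and $S=\sum_kf_k$. Then there are positive elements $b_z\in M\cap L^1(M)$, $z\in\Zdb$, such that
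\begin{equation}\label{3Order}
\sum_{a\in A}f_{z+a}\leq2\delta S+K+b_z,\qquad z\in\Zdb,
\end{equation}
and $\sum_z\tau(b_z)\leq\theta(K)\,m\,\tau(S)$.
\end{definition}

\begin{lemma}\label{3Quad}
Let $K$, $(f_k)$ and $S$ be as above, and put $s=\tau(S)$. There is an even, positive definite function $R\colon\Zdb\to[0,\infty)$, supported in $(-2N,2N)$, with
\begin{equation}\label{3R}
R(0)\leq s/K,\qquad\sum_hR(h)\leq s/\delta,
\end{equation}
such that \eqref{3Order} holds for some positive $b_z\in M\cap L^1(M)$ satisfying
$$
\sum_z\tau(b_z)\leq\frac14\sum_{a,a'\in I}Y_aY_{a'}R(a-a').
$$
\end{lemma}

\begin{proof}
Set $D=K+\delta S$, $g_k=D^{-1/4}f_kD^{-1/4}$ and $R(h)=\sum_k\tau(g_kg_{k+h})$. This function is even and positive definite, and it is non-negative because $g_k\geq0$. We have $\norm{g_k}_2^2\leq K^{-1}\tau(f_k)$ and $\sum_hR(h)=\tau(S^2D^{-1})\leq s/\delta$. This gives \eqref{3R}.

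Let $y_z=\sum_{a\in I}Y_af_{z+a}$ and $b_z=(y_z-D)_+$. Then $\sum_{a\in A}f_{z+a}\leq\delta S+y_z\leq\delta S+D+b_z$, which is \eqref{3Order}. By Lemma \ref{2Excess}(ii),
$$
4\sum_z\tau(b_z)\leq\sum_z\Bigl\Vert\sum_{a\in I}Y_ag_{z+a}\Bigr\Vert_2^2=\sum_{a,a'\in I}Y_aY_{a'}R(a-a').\qedhere
$$
\end{proof}

\begin{proposition}\label{3Log}
If \eqref{3Good} holds, then $A$ has property $(E_\theta)$ in every $M$, with $\theta(K)=\min\{2,Cj/K\}$.
\end{proposition}

\begin{proof}
The choice $b_z=\sum_{a\in A}f_{z+a}$ gives the bound $2$. The other bound follows from Lemma \ref{3Quad}, since the quadratic form there is at most $\norm{\widehat Y}_\infty^2R(0)$.
\end{proof}

\section{Removing the logarithm}\label{4}

In this section we obtain $(E_\theta)$ with a function $\theta$ which decays like a power of $K$ and does not depend on $j$.

\subsection{An inequality for Gaussian vectors}

In this subsection and the next, $n$ denotes the order of a cyclic group $\Zdb_n$. Let
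$$
H(x,y)=n^{-1/2}\bigl(\cos(2\pi xy/n)+\sin(2\pi xy/n)\bigr),\qquad x,y\in\Zdb_n,
$$
be the Hartley matrix. It is real, symmetric and orthogonal, and its entries have modulus at most $\sqrt{2/n}$. Set
$$
\mathcal W=\bigl\{w\colon\Zdb_n\to\mathbb R\ :\ w\geq0,\ Hw\geq0,\ \norm w_1+\norm{Hw}_1\leq1\bigr\},
$$
where the inequalities are entrywise and the norms refer to counting measure.

\begin{proposition}\label{4Gauss}
Let $C_0\geq1$. Let $(Z(y))_{y\in\Zdb_n}$ be a centred real Gaussian vector whose covariance matrix $\rho$ satisfies
\begin{equation}\label{4Hyp}
\rho(y,y)\leq1,\qquad\norm\rho\leq C_0\sqrt n,\qquad\sum_{y'}|\rho(y,y')|^5\leq C_0,
\end{equation}
for all $y$. If $n$ is large enough in terms of $C_0$, then with probability at least $1-n^{-10}$,
$$
\sup_{w\in\mathcal W}\ \sum_yw(y)Z(y)^{10}\leq C_1,
$$
where $C_1$ depends only on $C_0$.
\end{proposition}

The trivial bound is $(\log n)^5$. A loss of a similar nature arises for the Lov\'asz number of random circulant graphs, and was removed in \cite{CHHWY}. In our application $Z$ is built from as few as $\sqrt n$ independent variables. We shall iterate the operation ``take a tenth Wick power, then apply $H$''. The resulting polynomials stay nearly Gaussian, whereas their pairings with $w$ or $Hw$ grow doubly exponentially if the conclusion fails. As in the fourth moment theorem \cite{NP}, closeness to a Gaussian is measured by contractions of tensors.

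We recall some facts on Wiener chaos; see \cite[Chapters 3, 5 and 7]{Ja}. Write $Z(y)=I_1(\psi_y)$, where $\psi_y$ lies in a finite-dimensional real Hilbert space $\mathcal H$ and $I_d$ denotes the Wiener integral on $\mathcal H^{\otimes d}$. The map $I_d$ is invariant under permutations of the indices, and
$$
\Edb\, I_d(t)I_d(t')=\sum_{\pi\in S_d}\langle t,\pi t'\rangle.
$$
By the product formula, a product of Wiener integrals is the sum of the Wiener integrals of the contracted tensors, taken over all partial pairings of the indices with no pair inside a single factor. By hypercontractivity, $\norm P_r\leq r^{d/2}\norm P_2$ for $r\geq2$ and every Gaussian polynomial $P$ of degree at most $d$. Let $h_l(u;\sigma^2)$ be the monic Hermite polynomials for the variance $\sigma^2$. Then $I_l(\psi^{\otimes l})=h_l(I_1(\psi);\norm\psi^2)$, and there is an absolute constant $C$ such that
\begin{equation}\label{4Herm}
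h_{10}(u;\sigma^2)\geq\tfrac12u^{10}-C,\qquad u\in\mathbb R,\ \sigma^2\leq1.
\end{equation}

For $t\in\mathcal H^{\otimes d}$ and $J\subset\{1,\ldots,d\}$, let $\norm t_J$ be the norm of $t$ as an operator from $\mathcal H^{\otimes J}$ to $\mathcal H^{\otimes J^c}$. It is at most the Hilbert norm $\norm t$, and it is multiplicative on tensor products. Let $[t]$ be the maximum of $\norm t_J$ over all proper non-empty $J$. A contraction of $t$ with $t'$ has norm at most $\norm t\norm{t'}$. It has norm at most $[t]\norm{t'}$ if it uses some, but not all, of the indices of $t$.

Put $\varepsilon=2C_0n^{-1/4}$. A family $(t_y)_{y\in\Zdb_n}$ of symmetric tensors of order $d\geq2$ will be called \emph{flat} if $[t_y]\leq\varepsilon$ for all $y$, and the covariance matrix $\Gamma$ of the variables $I_d(t_y)$ satisfies $\norm\Gamma\leq1$. In this case the operator $V\colon\ell^2(\Zdb_n)\to\mathcal H^{\otimes d}$ with columns $t_y$ is a contraction, and in particular $\norm{t_y}\leq1$.

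In the next two lemmas we assume that $d\leq(\log\log n)^2$ and that $n$ is large. Then $(10d)^{10d}$ and $(C\log n)^{10d}$ are $n^{o(1)}$, uniformly in $d$.

\begin{lemma}\label{4Step}
Let $(t_y)$ be flat of order $d$, and let $c=(2\cdot10!)^{-1/2}$. Then the symmetrisations of the tensors
$$
c\sum_yH(x,y)\,t_y^{\otimes10},\qquad x\in\Zdb_n,
$$
form a flat family of order $10d$.
\end{lemma}

\begin{proof}
The $10d$ indices fall into ten blocks of size $d$. Symmetrisation does not increase $[\,\cdot\,]$, so we fix a proper non-empty set $J$ of indices and estimate the $J$-norm of $u=\sum_yH(x,y)t_y^{\otimes10}$. Say that a block is split if it meets both $J$ and $J^c$.

Suppose that $J$ and $J^c$ each contain a whole block. Then $u$ factors as
$$
(V\otimes1)\Bigl(\bigoplus_yH(x,y)u_y\Bigr)(V^*\otimes1)
$$
with contractions $u_y$, so $\norm u_J\leq\sqrt{2/n}\leq\varepsilon$. Suppose that exactly one of $J,J^c$ contains a whole block. Then another block is split. Up to transposition, $u$ is the product of $V\otimes1$ and a column $(H(x,y)u_y)_y$ with $\norm{u_y}\leq\varepsilon$. Hence $\norm u_J\leq\varepsilon(\sum_yH(x,y)^2)^{1/2}=\varepsilon$. In the remaining case all blocks are split, and $\norm u_J\leq\sqrt n\,\varepsilon^{10}\leq\varepsilon$.

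Next, the covariance matrix of the variables $I_{10d}(t_y^{\otimes10})$ has entries
$$
\sum_{\pi\in S_{10d}}\langle t_y^{\otimes10},\pi t_{y'}^{\otimes10}\rangle.
$$
The permutations which map every block onto a block contribute $10!\,\Gamma(y,y')^{10}$. Consider any other $\pi$, and let $l\leq8$ be the number of blocks that it maps onto blocks. These produce the factor $\langle t_y,t_{y'}\rangle^l$; remove them from both sides. Each of the $10-l$ remaining blocks on the right meets at least two blocks on the left. A uniformly random union $J$ of left blocks therefore splits it with probability at least $\frac12$. So some such $J$ splits at least $\lceil(10-l)/2\rceil$ right blocks. Across $J$, the left tensor has rank one and norm at most $1$. Consequently
$$
|\langle t_y^{\otimes10},\pi t_{y'}^{\otimes10}\rangle|\leq|\Gamma(y,y')|^l\varepsilon^{\lceil(10-l)/2\rceil}\leq\varepsilon\,\Gamma(y,y')^2+\varepsilon^5,
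$$
the two terms covering the cases $l\geq2$ and $l\leq1$. Since $\sum_{y'}\Gamma(y,y')^2\leq1$, Schur's test bounds the norm of the covariance matrix by
$$
10!+(10d)!\,(\varepsilon+n\varepsilon^5)\leq2\cdot10!.
$$
As $H$ is orthogonal, the lemma follows.
\end{proof}

\begin{lemma}\label{4Near}
Let $(t_y)$ be flat of order $d$, and let $v(y)=I_d(t_y)$. With probability at least $1-2n^{-11}$, we have for all $y$
$$
I_{10d}(t_y^{\otimes10})\geq\tfrac12v(y)^{10}-C\qquad\hbox{and}\qquad|v(y)|\leq C\sqrt{\log n},
$$
where $C$ is an absolute constant.
\end{lemma}

\begin{proof}
Fix $y$ and write $t=t_y$, $v=v(y)$ and $\sigma^2=\Gamma(y,y)\leq1$. Let $r$ be the least even integer larger than $12\log n$. Any random variable $P$ satisfies $|P|\leq e\norm P_r$ outside an event of probability $n^{-12}$.

For $l\leq10$, expand $v^l$ by the product formula. Suppose that a pairing joins two of the factors by a number of pairs strictly between $0$ and $d$. Contracting these two factors first, we see that the resulting tensor has norm at most $\varepsilon$. Every other pairing matches some of the factors completely and leaves the others untouched. Therefore
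$$
v^l=\sum_{i\leq l/2}\frac{l!\,\sigma^{2i}}{2^i\,i!\,(l-2i)!}\,I_{(l-2i)d}\bigl(t^{\otimes(l-2i)}\bigr)+P_l,\qquad\norm{P_l}_2\leq n^{o(1)}\varepsilon.
$$
The same triangular system, without the $P_l$, expresses $u^l$ in terms of the $h_{l-2i}(u;\sigma^2)$. Inverting it and using hypercontractivity, we obtain
$$
\norm{I_{10d}(t^{\otimes10})-h_{10}(v;\sigma^2)}_r\leq n^{o(1)}\varepsilon\leq1.
$$
With \eqref{4Herm} and a union bound over $y$, this gives the first inequality.

The product formula also expresses $|\nabla v|^2$ through the contractions of $t$ with itself along $1,\ldots,d$ indices. The full contraction contributes $d\sigma^2$, and the others have norm at most $\varepsilon$. Hence $\norm{d^{-1}|\nabla v|^2}_{r/2}\leq\sigma^2+n^{o(1)}\varepsilon\leq2$. Since $v$ belongs to the $d$-th chaos, Gaussian integration by parts yields
$$
\Edb\,v^r=(r-1)\,\Edb\bigl(v^{r-2}d^{-1}|\nabla v|^2\bigr)\leq2r\norm v_r^{r-2}.
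$$
Thus $\norm v_r\leq\sqrt{2r}$, and the second inequality follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{4Gauss}]
Let $c_1=(10!\,C_0)^{-1/2}$ and $t_x^{(1)}=c_1\sum_yH(x,y)\psi_y^{\otimes10}$. We check that this family is flat. Let $\rho^{\circ l}$ be the $l$-th entrywise power of $\rho$. It is the Gram matrix of $(\psi_y^{\otimes l})_y$. By \eqref{4Hyp}, $\norm{\rho^{\circ l}}\leq\norm\rho\leq C_0\sqrt n$ for $l\geq1$, and $\norm{\rho^{\circ l}}\leq C_0$ for $l\geq5$. The covariance matrix $10!\,c_1^2H\rho^{\circ10}H$ therefore has norm at most $1$. If $|J|=l$ and $1\leq l\leq9$, then
$$
\norm{t_x^{(1)}}_J\leq\sqrt{2/n}\,\norm{\rho^{\circ l}}^{1/2}\norm{\rho^{\circ(10-l)}}^{1/2}\leq\varepsilon.
$$

Let $k_0$ be the least integer with $9^{k_0-1}\geq2\log\log n$. Then $10^{k_0}\leq(\log\log n)^2$ for large $n$. Lemma \ref{4Step} provides successive flat families $t^{(k)}$ of order $10^k$, for $k\leq k_0$. Let $v_k(y)$ be the Wiener integral of $t^{(k)}_y$. With probability at least $1-n^{-10}$, the conclusion of Lemma \ref{4Near} holds for all these families. We work on this event.

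Let $w\in\mathcal W$ and put $a_k=\langle v_k,H^kw\rangle$. Since $H^2$ is the identity, each $H^kw$ is non-negative and has total mass at most $1$. By the orthogonality of $H$, Lemma \ref{4Near} and Jensen's inequality,
$$
a_{k+1}=c\sum_yI_{10^{k+1}}\bigl((t_y^{(k)})^{\otimes10}\bigr)(H^kw)(y)\geq c\bigl(\tfrac12a_k^{10}-C\bigr).
$$
So there is an absolute constant $a_*\geq2$ such that $a_k\geq a_*$ implies $a_{k+1}\geq a_k^9$. If $a_1\geq a_*$, then $a_{k_0}\geq2^{9^{k_0-1}}\geq\log n$. This is impossible for large $n$, because $|v_{k_0}|\leq C\sqrt{\log n}$. Hence
$$
c_1\sum_yw(y)\,h_{10}\bigl(Z(y);\rho(y,y)\bigr)=a_1<a_*,
$$
and we conclude with \eqref{4Herm}.
\end{proof}

\subsection{The range $\alpha\leq\frac12$}

\begin{proposition}\label{4Half}
Assume that $\alpha\leq\frac12$. Almost surely, for all large $j$, the set $A_j$ has property $(E_\theta)$ in every $M$, with $\theta(K)=CK^{-4/5}$.
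\end{proposition}

\begin{proof}
Take $n=8N$, and consider on $\mathbb R^I$ the seminorm
$$
\norm c_*=\sup_{w\in\mathcal W}\Bigl(\sum_yw(y)|\widehat c(y/n)|^{10}\Bigr)^{1/10}\leq\sum_{a\in I}|c_a|.
$$
We first show that $\norm Y_*\lesssim\sqrt m$ almost surely for all large $j$.

Let $(\gamma_a)$ be standard Gaussian variables, independent of each other and of $(X_a)$. Condition on a set $A$ satisfying \eqref{3Good}. Let $Z(y)$ be either the real or the imaginary part of $|A|^{-1/2}\sum_{a\in A}\gamma_ae^{2\pi iay/n}$. Its covariance is
$$
\rho(y,y')=\tfrac12{\rm Re}\bigl(\varphi(y-y')\pm\varphi(y+y')\bigr),\qquad\varphi(y)=|A|^{-1}\widehat X(y/n).
$$
We have $\rho(y,y)\leq1$. By the orthogonality of characters and since $m\geq\sqrt N$, we have $\norm\rho\leq n/|A|\lesssim\sqrt n$. By \eqref{3Mu} and \eqref{3Good},
$$
|\varphi(y)|\lesssim(1+|y|)^{-1}+\sqrt{\Lambda/m},\qquad|y|\leq n/2,
$$
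so $\sum_y|\varphi(y)|^5\lesssim1$. Thus Proposition \ref{4Gauss} applies. Removing the conditioning, we find that the sequence $G=(\sqrt{2\pi}\,\gamma_aX_a)_{a\in I}$ satisfies $\Pdb(\norm G_*>C\sqrt m)\lesssim N^{-10}$. Since $\Edb\norm G_*^2\lesssim N^2$, it follows that $\Edb(\norm G_*-C\sqrt m)_+\lesssim N^{-4}$.

Let $\epsilon_a$ be the sign of $\gamma_a$. Symmetrisation and Jensen's inequality give
$$
\Edb\,\Psi(Y)\leq\Edb\,\Psi\bigl((2\epsilon_aX_a)_a\bigr)\leq\Edb\,\Psi(G)
$$
for every convex function $\Psi$ on $\mathbb R^I$. Taking $\Psi=(\norm\cdot_*-C\sqrt m)_+$, we obtain $\Pdb(\norm Y_*>C\sqrt m+1)\lesssim N^{-4}$. The claim follows from the Borel--Cantelli lemma.

Now let $R$ be given by Lemma \ref{3Quad}, regard it as a function on $\Zdb_n$, and put $w=n^{-1/2}HR$. Since $R$ is even and positive definite, $w\geq0$ and $\norm w_1=R(0)\leq s/K$. Moreover $Hw=n^{-1/2}R\geq0$, and
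\begin{equation}\label{4Mass}
\norm{Hw}_1\leq\frac{s}{\delta\sqrt n}\leq s,
\end{equation}
because $\alpha\leq\frac12$. Hence $w\in2s\mathcal W$. By Fourier inversion and H\"older's inequality,
$$
\sum_{a,a'\in I}Y_aY_{a'}R(a-a')=\sum_yw(y)|\widehat Y(y/n)|^2\leq(s/K)^{4/5}(2s)^{1/5}\norm Y_*^2\lesssim K^{-4/5}ms.
$$
The result follows from Lemma \ref{3Quad}.
\end{proof}

\subsection{The commutative case}

Throughout this subsection $\frac12<\alpha<\frac23$. For $h\in\Zdb$, let $r(h)$ be the number of $(a,b)\in A^2$ with $a-b=h$, and let $\bar r(h)$ be the sum of $\mu_a\mu_b$ over all $(a,b)\in I^2$ with $a-b=h$. For $U\subset\{1,\ldots,2N\}$, let $\nu(U)$ be the largest number of pairwise disjoint two-element sets $\{a,b\}\subset A$ with $a-b\in U-U$. Put
$$
\lambda(U)=\frac12\sum_{u,v\in U,\ u\neq v}\bar r(u-v).
$$

\begin{lemma}\label{4Events}
Almost surely, the following hold for all large $j$.
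\begin{itemize}
\item[(i)] $r(h)\leq\Lambda$ for all $h\neq0$.
\item[(ii)] There are at most $m$ pairs $(a,b)\in A^2$ with $a\neq b$ and $2a-b\in A$.
\item[(iii)] $\nu(U)\leq(1+\Lambda^{-2})\lambda(U)+6\Lambda^3|U|$ for all $U\subset\{1,\ldots,2N\}$.
\end{itemize}
\end{lemma}

\begin{proof}
We show that the probabilities of failure are summable in $j$.

(i) For $h\neq0$, the pairs in $I$ with difference $h$ can be divided into two families of disjoint pairs. So $r(h)$ is the sum of two sums of independent B}rnoulli variables, each with mean at most $N\delta^2\leq1$. Thus $\Pdb(r(h)>\Lambda)\leq2/\lceil\Lambda/2\rceil!\leq N^{-3}$ for large $N$, and we sum over $|h|<N$.

(ii) The expected number of such pairs is at most $N^2\delta^3=mN^{1-2\alpha}$. Apply Markov's inequality.

(iii) We use the standard bound for disjoint families; see \cite[Chapter 2]{JLR}. By independence, the expected number of families of $k$ disjoint pairs as in the definition of $\nu(U)$ is at most $\lambda(U)^k/k!$. There are always at least $\binom{\nu(U)}k$ such families. Hence $\Edb(1+\eta)^{\nu(U)}\leq e^{\eta\lambda(U)}$ for $\eta>0$, and so
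$$
\Pdb\bigl(\nu(U)\log(1+\eta)>\eta\lambda(U)+3\Lambda|U|\bigr)\leq N^{-3|U|}.
$$
The sum over all non-empty $U$ is $O(N^{-2})$. Take $\eta=\Lambda^{-2}$ and use $\log(1+\eta)\geq\eta/(1+\eta)$.
\end{proof}

Assume from now on that $N$ is large and that \eqref{3Good} and (i)--(iii) hold. For $E\subset\{1,\ldots,2N\}$, write
$$
s=|E|,\qquad d(z)=\sum_{a\in A}1_E(z+a),\qquad\bar d(z)=\sum_{a\in I}\mu_a1_E(z+a).
$$
Then $\bar d\leq\delta s$ and $\sum_z\bar d(z)\leq ms$. By Plancherel's identity,
\begin{equation}\label{4Planch}
\sum_z(d(z)-\bar d(z))^2\lesssim\Lambda ms.
\end{equation}
If $\delta s\leq\Lambda^2$, it follows that
\begin{equation}\label{4Crude}
\sum_z\bar d(z)^2\leq\Lambda^2ms,\qquad\sum_zd(z)^2\lesssim\Lambda^2ms,\qquad\sum_{d(z)>\Lambda^4}d(z)\lesssim\Lambda^{-2}ms.
\end{equation}

\begin{lemma}\label{4Coll}
If $\delta s\leq\Lambda^2$, then
$$
\sum_{d(z)\leq\Lambda^4}d(z)(d(z)-1)\leq\sum_z\bar d(z)^2+Cms.
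$$
\end{lemma}

\begin{proof}
Denote the left-hand side by $P$, and put $\bar P=\sum_z\bar d(z)^2=\sum_{u,v\in E}\bar r(u-v)$. Call a \emph{collision} an unordered pair $\{(u,a),(v,b)\}$ of distinct elements of $E\times A$ such that $u-a=v-b$ and $d(u-a)\leq\Lambda^4$. There are $P/2$ collisions, and each has $u\neq v$ and $a\neq b$. We call $w=u+b=v+a$ the \emph{apex} of the collision. Let $d^*=1_E*1_A$. Counting the solutions of $u-a=v-b$ in two ways gives $\sum_wd^*(w)^2=\sum_zd(z)^2\lesssim\Lambda^2ms$.

We first discard two types of collisions. The first type consists of those for which $2a-b\in A$ or $2b-a\in A$. By (ii), there are at most $ms$ of them. The second type consists of those whose apex lies in
$$
F=\{w:d^*(w)>m\Lambda^{-5}\}.
$$
Since $s\leq\Lambda^2N/m$ and $N/m^3=N^{3\alpha-2}$, we have
$$
|F|\lesssim\Lambda^{12}s/m\leq\Lambda^{14}N/m^2,\qquad\hbox{hence}\qquad|F|\leq m/\Lambda.
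$$
Put $g=d^*1_F$. By (i),
$$
\norm{g*1_{-A}}_2^2=\sum_{w,w'}r(w-w')g(w)g(w')\leq(2m+\Lambda|F|)\norm g_2^2\leq3m\norm g_2^2.
$$
As $\norm g_2^2=\langle1_E,g*1_{-A}\rangle$, this gives $\norm g_2^2\leq3ms$. At most $d^*(w)^2$ collisions have apex $w$, so there are at most $3ms$ collisions of the second type. The set $\mathcal C$ of remaining collisions thus satisfies
$$
P/2-4ms\leq|\mathcal C|\lesssim\Lambda^2ms.
$$

Say that two distinct members of $\mathcal C$ are in \emph{conflict} if they share an element of $A$. Write them as $\{(u,a),(v,b)\}$ and $\{(u',a),(v',b')\}$. We count conflicts according to the cardinality of $\{u,v,u',v'\}$.

\emph{Two points.} If $(u',v')=(u,v)$, the collisions are equal. If $(u',v')=(v,u)$, then $b'=2a-b$, and they have been discarded. So this case does not occur.

\emph{Three points.} If $u'\in\{u,v\}$, then the first collision leaves at most four choices for $(u',a)$, and then at most $\Lambda^4$ choices for $(v',b')$. The case $u\in\{u',v'\}$ is symmetric. Otherwise $v=v'$, and $u+b=v+a=u'+b'$ are three representations of a point outside $F$. The number of conflicts with three points is therefore at most
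$$
8\Lambda^4|\mathcal C|+\sum_{w\notin F}d^*(w)^3\lesssim\Lambda^2ms\,(\Lambda^4+m\Lambda^{-5}).
$$

\emph{Four points.} Each $a\in A$ occurs in at most $s\Lambda^4$ collisions. So there are at most $2s\Lambda^4|\mathcal C|$ such conflicts.

Keeping $A$ fixed, form $U\subset E$ by retaining each point independently with probability $q=\Lambda^3/m$. A collision \emph{survives} if $u,v\in U$, which has probability $q^2$. The expected number of conflicts between surviving collisions is
\begin{equation}\label{4Conf}
\lesssim q^2\Lambda^2ms\bigl(q\Lambda^4+qm\Lambda^{-5}+q^2s\Lambda^4\bigr)\lesssim q^2ms.
\end{equation}
Here we used $q^2s\Lambda^4\leq\Lambda^{12}N/m^3\leq\Lambda^{-2}$. Delete one collision from each such conflict. The pairs $\{a,b\}$ of the collisions that are left are disjoint, and they satisfy $a-b\in U-U$. Averaging over $U$, and using (iii), we obtain
$$
q^2(P/2-Cms)\leq\Edb_U\,\nu(U)\leq(1+\Lambda^{-2})q^2\bar P/2+6\Lambda^3qs.
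$$
Since $\Lambda^3qs=q^2ms$ and $\bar P\leq\Lambda^2ms$, the lemma follows.
\end{proof}

\begin{proposition}\label{4Comm}
Assume that $\frac12<\alpha<\frac23$. Almost surely, for all large $j$, the set $A_j$ has property $(E_\theta)$ in every commutative $M$, with $\theta(K)=CK^{-1/2}$.
\end{proposition}

\begin{proof}
It suffices to prove that, for all $E\subset\{1,\ldots,2N\}$ and $K\geq1$,
\begin{equation}\label{4Sets}
\sum_z\bigl(d(z)-2\delta s-K\bigr)_+\lesssim K^{-1/2}ms.
\end{equation}
Indeed, by writing $f=\int_0^11_{\{f>t\}}\,dt$ and using convexity, we extend \eqref{4Sets} to all scalar sequences with values in $[0,1]$. We then realise $M$ as an $L^\infty$-space, apply the scalar inequality at each point, and integrate.

Since $\bar d\leq\delta s$, we have
\begin{equation}\label{4Point}
\bigl(d(z)-2\delta s-K\bigr)_+\leq\frac{(d(z)-\bar d(z))^2}{4(K+\delta s)}.
\end{equation}
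If $K+\delta s\geq\Lambda^2$, then \eqref{4Sets} follows from \eqref{4Planch}. Assume therefore that $K+\delta s\leq\Lambda^2$. By \eqref{4Crude}, the points with $d(z)>\Lambda^4$ contribute $O(ms/K)$ to \eqref{4Sets}. Let $\sum'$ denote summation over the other points.

By \eqref{3Mu}, $\norm{\widehat\mu}_{L^1}\lesssim\delta\Lambda$. Hence
$$
\Bigl|\sum_z(d(z)-\bar d(z))\bar d(z)\Bigr|\leq s^2\norm{\widehat Y}_\infty\norm{\widehat\mu}_{L^1}\lesssim\Lambda^{7/2}\sqrt m\,s\lesssim ms.
$$
Together with $\bar d\leq\Lambda^2$ and \eqref{4Crude}, this gives $\sum'd\bar d\geq\sum_z\bar d(z)^2-Cms$. By Lemma \ref{4Coll} and $\sum_zd(z)\leq2ms$,
$$
\sum\nolimits'(d-\bar d)^2=\sum\nolimits'd(d-1)+\sum\nolimits'd-2\sum\nolimits'd\bar d+\sum\nolimits'\bar d^2\lesssim ms.
$$
In view of \eqref{4Point}, this proves \eqref{4Sets}.
\end{proof}

\section{Pointwise convergence}\label{5}

\subsection{Positive Dunford--Schwartz operators}

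Let $T\colon M\to M$ be a positive Dunford--Schwartz operator, that is, a positive map with $T(1)\leq1$ and $\tau\circ T\leq\tau$ on $M_+$. We keep the notation $T$ for its positive contractive extensions to the spaces $L^p(M)$. Set
$$
A_L(x)=\frac1L\sum_{n=1}^LT^n(x),\qquad B_L(x)=\frac1{W_L}\sum_{n=1}^LX_nT^n(x).
$$
Let $Q$ be the strong limit of $(A_L)$ on $L^2(M)$. Its restriction to $L^1(M)\cap L^2(M)$ extends to a positive contraction on $L^1(M)$, again denoted by $Q$; see \cite[Section 2]{CLZ}. We use two known results.

The first is Yeadon's inequality \cite{Y} (see also \cite[Section 1]{JX}). For $x\in L^1(M)_+$, there is a projection $e$ such that
\begin{equation}\label{5Yeadon}
\tau(1-e)\leq2\tau(x)\qquad\hbox{and}\qquad eA_L(x)e\leq1,\quad L\geq1.
\end{equation}
The second is the case $p=2$ of \cite[Theorem 5.2]{LZ}. Almost surely,
\begin{equation}\label{5L2}
B_L(x)\longrightarrow Q(x)\quad\hbox{b.a.u.}\quad\hbox{for all }x\in L^2(M).
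\end{equation}
The null set in \eqref{5L2} does not depend on $M$ or $T$. Indeed, the proof in \cite{LZ} involves $\omega$ only through bounds for the scalar quantities $\sum_{n\leq L}X_n$ and $\sup_t|\sum_{n\leq L}Y_ne^{2\pi int}|$.

The next lemma transfers $(E_\theta)$ to $T$. It exploits the gap between $0$ and the block $I$, and requires no inverse of $T$.

\begin{lemma}\label{5Transfer}
Suppose that $A$ has property $(E_\theta)$ in $M$. Let $K\geq1$, and let $f\in M\cap L^1(M)$ satisfy $0\leq f\leq1$. There is $b\in L^1(M)_+$ with $\tau(b)\leq3\theta(K)\tau(f)$ such that
$$
\frac1m\sum_{a\in A}T^{a-N/2}(f)\leq4A_{2N}(f)+\frac Km+b.
$$
\end{lemma}

\begin{proof}
Apply $(E_\theta)$ with $f_k=T^k(f)$ for $1\leq k\leq3N/2$, and $f_k=0$ otherwise. Then $\tau(S)\leq\frac32N\tau(f)$. So there is an integer $0\leq i<N/2$ such that $z=-N/2-i$ satisfies $\tau(b_z)\leq3\theta(K)m\tau(f)$. For this $z$, we have $f_{z+a}=T^{z+a}(f)$ for all $a\in I$. Apply $T^i$ to \eqref{3Order} and divide by $m$. Since $T^i(S)\leq2NA_{2N}(f)$, the result holds with $b=m^{-1}T^i(b_z)$.
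\end{proof}

For $x\in L^1(M)_+$, define
$$
\phi(n,t)=\tau\bigl((T^n(x)-t)_+\bigr),\qquad n\geq0,\ t>0.
$$
This function is non-increasing in $t$. It is also non-increasing in $n$, by Lemma \ref{2Excess}(i), because $T(y)\leq t+T((y-t)_+)$ for $y\in L^1(M)_+$. For $c>0$, put
$$
\eta_j(c)=\phi(2^{j-1},cm_j)-\phi(2^{j+1},2cm_j)\geq0.
$$

\begin{lemma}\label{5Tele}
Let $\kappa=\lceil1/(1-\alpha)\rceil$. For all $c>0$ and $j_1\geq1$,
$$
\sum_{j\geq j_1}\eta_j(c)\leq\kappa\,\tau\bigl((x-cm_{j_1})_+\bigr)\leq\kappa\,\tau(x).
$$
\end{lemma}

\begin{proof}
The sequence $u_j=\phi(2^{j-1},cm_j)$ is non-increasing. Since $\kappa\geq2$ and $m_{j+\kappa}\geq2m_j$, we have $\eta_j(c)\leq u_j-u_{j+\kappa}$. The sum is therefore at most $\kappa u_{j_1}\leq\kappa\,\phi(0,cm_{j_1})$.
\end{proof}

\subsection{Almost sure convergence of random ergodic averages}

\begin{theorem}\label{5Main}
Let $0<\alpha<1$. There are a set $\Omega'\subset\Omega$ of probability one and constants $C_\omega$, $\omega\in\Omega'$, with the following property. Let $(M,\tau)$ be a semifinite von Neumann algebra, and let $T$ be a positive Dunford--Schwartz operator on $M$. Set
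$$
\Phi(t)=\begin{cases}t&\hbox{if $\alpha\leq\frac12$,}\\ t&\hbox{if $\alpha<\frac23$ and $M$ is commutative,}\\ t\log\log(e^e+t)&\hbox{otherwise.}\end{cases}
$$
Then, for every $\omega\in\Omega'$:
\begin{itemize}
\item[(1)] For all $x\in L^\Phi(M)_+$ and $\lambda>0$, there is a projection $e\in M$ such that
$$
\tau(1-e)\leq C_\omega\,\tau\bigl(\Phi(x/\lambda)\bigr)\qquad\hbox{and}\qquad\sup_{L\geq1}\norm{eB_L(x)e}_\infty\leq\lambda.
$$
\item[(2)] For all $x\in L^\Phi(M)$,
$$
\frac1{W_L}\sum_{n=1}^LX_n(\omega)T^n(x)\longrightarrow Q(x)\quad\hbox{b.a.u.\ as }L\to\infty.
$$
\item[(3)] For all $x\in L^\Phi(M)$,
$$
\frac1k\sum_{i=1}^kT^{n_i(\omega)}(x)\longrightarrow Q(x)\quad\hbox{b.a.u.\ as }k\to\infty.
$$
\end{itemize}
\end{theorem}

\begin{proof}
Let $\Omega'$ be the event on which the law of large numbers and \eqref{5L2} hold, together with the almost sure conclusions of Lemma \ref{3Fourier} and, in their respective ranges, of Propositions \ref{4Half} and \ref{4Comm}. Fix $\omega\in\Omega'$. There is $j_0$, depending only on $\omega$, such that for $j\geq j_0$ we have $|A_j|\leq2m_j$ and $A_j$ has property $(E_{\theta_j})$ in $M$. Here we may take
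$$
\theta_j(K)=CK^{-1/2}\quad\hbox{if }\Phi(t)=t,\qquad\theta_j(K)=\min\{2,Cj/K\}\quad\hbox{otherwise}.
$$

We prove (1). By scaling, it is enough to find $e$ with $\tau(1-e)\leq C_\omega\tau(\Phi(x))$ and $eB_L(x)e\leq C$ for all $L$. Fix $j\geq j_0$ and decompose
$$
y=T^{N/2}(x)=\ell+h,\qquad\ell=\min(y,m),\qquad h=(y-m)_+.
$$

We begin with $h$. For $a\in A$, let $h_a=T^{a-N/2}(h)$ and $r_a=\chi_{(m,\infty)}(h_a)$. We have $\tau(h_a)\leq\phi(N/2,m)$. Also $T^a(x)\leq m+h_a\leq2m+(h_a-m)_+$, so Lemma \ref{2Excess}(i) gives
$$
\tau\bigl((h_a-m)_+\bigr)\geq\phi(a,2m)\geq\phi(2N,2m).
$$
Consequently
$$
m\,\tau(r_a)+\tau\bigl(h_a(1-r_a)\bigr)=\tau(h_a)-\tau\bigl((h_a-m)_+\bigr)\leq\eta_j(1).
$$
Put $p_j=\bigvee_{a\in A}r_a$ and $b'_j=m^{-1}\sum_{a\in A}h_a(1-r_a)$. Then
\begin{equation}\label{5High}
\tau(p_j)+\tau(b_j')\leq2\eta_j(1),
\end{equation}
and $e\bigl(m^{-1}\sum_{a\in A}h_a\bigr)e=eb'_je$ for every projection $e\leq1-p_j$.

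Next write $\ell=\sum_{i\geq0}\ell_i$, where
$$
\ell_i=\min(y,2^{-i}m)-\min(y,2^{-i-1}m).
$$
We have $0\leq\ell_i\leq2^{-i-1}m$ and
$$
\tau(\ell_i)=\phi(N/2,2^{-i-1}m)-\phi(N/2,2^{-i}m)\leq\eta_j(2^{-i-1}).
$$
Apply Lemma \ref{5Transfer} to $f=2^{i+1}m^{-1}\ell_i$ with $K=2^{i/2}$, multiply by $2^{-i-1}m$, and sum over $i$. Since $\sum_{i\geq0}2^{-i/2-1}\leq2$ and $4A_{2N}(\ell)\leq6A_{3N}(x)$, we obtain
\begin{equation}\label{5Low}
\frac1m\sum_{a\in A}T^{a-N/2}(\ell)\leq6A_{3N}(x)+2+b_j,
\end{equation}
where $b_j\geq0$ and $\tau(b_j)\leq3\sum_{i\geq0}\theta_j(2^{i/2})\eta_j(2^{-i-1})$.

We claim that
\begin{equation}\label{5Sum}
\sum_{j\geq j_0}\tau(b_j)\lesssim\tau(\Phi(x)).
\end{equation}
If $\Phi(t)=t$, this follows from Lemma \ref{5Tele}, because $\sum_i2^{-i/4}<\infty$. In the other case, we use $\theta_j(2^{i/2})\lesssim2^{-i/4}$ for $j\leq2^{i/4}$, and $\theta_j\leq2$ for $j>2^{i/4}$. Lemma \ref{5Tele} then gives
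$$
\sum_{j\geq j_0}\tau(b_j)\lesssim\tau(x)+\sum_{i\geq0}\tau\bigl((x-t_i)_+\bigr),\qquad t_i=2^{(1-\alpha)2^{i/4}-i-1}.
$$
The number of $i$ with $t_i<t$ is $O(\log\log(e^e+t))$. Hence $\sum_i(t-t_i)_+\lesssim\Phi(t)$, and \eqref{5Sum} follows.

Now let $e_0$ be the projection given by \eqref{5Yeadon}, and set
$$
b=\sum_{n\leq2^{j_0}}T^n(x)+\sum_{j\geq j_0}(b_j+b_j'),\qquad e=e_0\wedge\chi_{[0,1]}(b)\wedge\bigwedge_{j\geq j_0}(1-p_j).
$$
By \eqref{5High}, \eqref{5Sum}, Lemma \ref{5Tele} and Chebyshev's inequality, $\tau(1-e)\leq C_\omega\tau(\Phi(x))$. By \eqref{5Low} and the line following \eqref{5High},
$$
e\Bigl(\sum_{a\in A_j}T^a(x)\Bigr)e\leq9m_j,\qquad j\geq j_0.
$$
Since the $T^n(x)$ are positive, it follows that
$$
W_L\,eB_L(x)e\leq1+9\sum_{j:\,2^j<L}m_j\lesssim W_L.
$$
This proves (1).

For (2), we may assume that $x\geq0$. Let $\varepsilon>0$. For each $k\geq1$, choose $c_k$ so large that $x_k=x\chi_{(c_k,\infty)}(x)$ satisfies $\tau(\Phi(2^kx_k))\leq2^{-k}\varepsilon$. Then $x-x_k\in M\cap L^1(M)\subset L^2(M)$. By (1), Chebyshev's inequality for $Q(x_k)$, and \eqref{5L2}, there is a projection $e_k$ with $\tau(1-e_k)\leq(C_\omega+2)2^{-k}\varepsilon$ such that
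$$
\sup_L\norm{e_kB_L(x_k)e_k}_\infty\leq2^{-k},\qquad\norm{e_kQ(x_k)e_k}_\infty\leq2^{-k},
$$
and $\norm{e_k(B_L-Q)(x-x_k)e_k}_\infty\to0$ as $L\to\infty$. The projection $e=\bigwedge_ke_k$ satisfies $\tau(1-e)\leq(C_\omega+2)\varepsilon$ and
$$
\limsup_L\norm{e(B_L(x)-Q(x))e}_\infty\leq2^{1-k}
$$
for all $k$. This proves (2).

Finally, the average in (3) equals $k^{-1}W_{n_k}B_{n_k}(x)$, and $k^{-1}W_{n_k}\to1$. We may shrink the projection obtained in (2), at an arbitrarily small cost in trace, so that $eQ(x)e$ is bounded. Then (3) follows.
\end{proof}

\begin{remark}\label{5Open}
One would like to take $\Phi(t)=t$ for all $\alpha<1$. This remains open for $\alpha>\frac12$ in general, and for $\alpha\geq\frac23$ in the commutative case. Section \ref{5} places no restriction on $\alpha$. It gives the $L^1$ theorem for all positive Dunford--Schwartz operators on $M$ whenever the sets $A_j$ eventually have property $(E_\theta)$ in $M$ for a fixed $\theta$ with $\sum_i\theta(2^{i/2})<\infty$. Our two proofs of this property stop at \eqref{4Mass}, which needs $\delta^{-1}\lesssim\sqrt N$, and at \eqref{4Conf}, which needs $N$ to be smaller than $m^3$ by a power of $\log N$. We do not claim that either threshold is sharp.
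\end{remark}

\end{document}
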